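\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1. }}{\hfill$\#$\par\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\N}{{\bf N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cH}{{\cal H}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cont}{\mathfrak{c}}

\begin{document}
\title{A topological criterion for the vanishing of
$\db$-cohomology and the Levi problem\\ in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
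\maketitle

\begin{abstract}
We prove that the $\db$-cohomology of an arbitrary open set in $\C^n$ vanishes
in all degrees $\ge q$ if and only if its rational homology relative to every
set $\{\re g>0\}$, with $g$ a quadratic polynomial, vanishes in all degrees
$\ge n+q$. For domains over Stein manifolds, local vanishing therefore implies
global vanishing. The proof is semiclassical. For high powers of a line bundle
with a continuous metric, it also gives a criterion for the absence of
exponentially small eigenvalues of the Hodge Laplacian.
\medskip\par\centerline{\bf R\'esum\'e}\smallskip
Nous caract\'erisons l'annulation de la $\db$-cohomologie d'un ouvert
quelconque de $\C^n$, en tout degr\'e $\ge q$, par une condition topologique.
On en d\'eduit que cette annulation est de nature locale. Un crit\`ere analogue
vaut pour les grandes puissances d'un fibr\'e en droites muni d'une m\'etrique
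continue.
\end{abstract}
\tableofcontents

\section{Introduction}\label{int}

Consider a holomorphic line bundle $L$ on a compact complex manifold of
dimension $n$, with a metric given locally by a weight $\phi$. Suppose that
$\phi$ is smooth and that $\partial\db\phi$ is non-degenerate, with $n_-$
negative eigenvalues. For large $k$ the Hodge Laplacian $\Delta_j$ on
$(0,j)$-forms with values in $L^k$ is then invertible when $j\ne n_-$, and in
degree $n_-$ Berman and Sj\"ostrand \cite{BS} describe the projection onto its
kernel to all orders. In the same way, the signature of the Levi form governs
the solvability of $\db$ on a smoothly bounded domain.

Both criteria require two derivatives. For domains without regularity, the
solution of the Levi problem says when the cohomology vanishes in all degrees
$\ge1$. We determine when it vanishes in all degrees $\ge q$, for every $q$.

The number $n_-$ can be read off without differentiating. Subtracting from
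$\phi$ the real part of a holomorphic polynomial $g$ leaves the curvature
unchanged, and the largest Morse index that a critical point of $\phi-\re g$
can have is $n+n_-$. Morse indices are recorded by the homology of sublevel
sets, and this makes sense for any continuous function and for any open set.

Our main result says that this homology is the only obstruction. For every open
set $\Omega\subset\C^n$ and every $q\ge1$,
\begin{equation}\label{int.1}
H^j(\Omega,\cO)=0\quad\hbox{for all }j\ge q
\end{equation}
holds if and only if
\begin{equation}\label{int.2}
H_j(\Omega,\Omega\cap\{\re g>0\};\Q)=0\quad\hbox{for all }j\ge n+q
\end{equation}
and all holomorphic polynomials $g$ of degree $\le2$. From this we obtain the
solution of the Levi problem in degree $q$: an unramified domain over a Stein
manifold satisfies (\ref{int.1}) as soon as it does so locally over the base.
The precise statement is Theorem \ref{main}.

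For a line bundle with a continuous metric there is a parallel result, Theorem
\ref{weights}. The operators $\Delta_j$, $j\ge q$, have no zero or
exponentially small eigenvalues, for all small smooth perturbations of $\phi$,
exactly when the sublevel sets of $\phi-\re g$ and of its perturbations have
no local relative homology in degrees $\ge n+q$.

The proofs are not effective. They concern the structure sheaf of a manifold;
general coherent sheaves and singular spaces are not treated.

\subsection{Overview}

Section \ref{rev} sets up sheaves of holomorphic functions of size $e^{O(k)}$.
The Weyl operators act on the corresponding cohomology, taken modulo
exponentially small terms. In Section \ref{weyl} we show that a non-zero
module of this kind contains an eigenvector of an operator linear in $z$ and
$k^{-1}\partial_z$. If it did not, a certain function on phase space would be
convex, and this would produce more than $O(k^n)$ independent polynomials of
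degree $O(k)$. An eigenvector lives in one variable less. By induction we
obtain in Section \ref{van} a vanishing theorem modulo exponentially small
terms.

The next two sections remove the error terms. In Section \ref{par} we show that
a finite system of exponential inequalities for holomorphic functions, if
solvable for infinitely many $k$, is solvable with a small loss for all large
$k$. In Section \ref{run} we deduce that on every Riemann domain, an
approximate cocycle on a large compact set is close to an exact global one. The
main theorems are proved in Section \ref{gl}, and Section \ref{ex} contains
examples.

\subsection{Historical remarks}

For $q=1$, the passage from local to global is due to K.~Oka \cite{Ok} and to
F.~Docquier and H.~Grauert \cite{DG}. A.~Andreotti and H.~Grauert \cite{AG}
proved (\ref{int.1}) in the presence of a smooth $q$-convex exhaustion, and
L.~H\"ormander \cite{Ho} gave the corresponding $L^2$ estimates. For $C^2$
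boundaries, M.~Eastwood and G.~Vigna Suria \cite{ES} showed that
(\ref{int.1}) is equivalent to a condition on the Levi form.

Without smoothness, the known results lose degrees. For exhaustions with
corners, see K.~Diederich and J.E.~Forn\ae ss \cite{DF} and K.~Matsumoto
\cite{Ma}. For locally $q$-complete domains, V.~V\^aj\^aitu \cite{Va} obtained
vanishing from degree $q+1$ on. J.C.~Ottem \cite{Ot} used torsion in homology
to show that, for line bundles, vanishing need not come from a smooth metric
with the expected signature.

The implication from (\ref{int.1}) to (\ref{int.2}) is of a classical kind; we
use the argument of J.-P.~Serre and G.~Sorani \cite{So}. The closest earlier
results in the opposite direction are A.~Ogus's description \cite{Og} of the
cohomological dimension of the complement of an algebraic variety by de Rham
cohomology, and Z.~S\l odkowski's work \cite{Sl} on the local maximum property.
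We know of no earlier geometric characterization of (\ref{int.1}) for arbitrary
open sets and arbitrary $q$. Small eigenvalues for smooth weights of varying
signature are studied in \cite{HM,Be2,HSV}.

The sheaves of Section \ref{rev} are variants of those of A.~D'Agnolo and
M.~Kashiwara \cite{DK} and of T.~Kuwagaki \cite{Ku}, with orders measured as in
A.~Robinson's valued field \cite{LR}. Lemma \ref{bern} is a quantitative form
of Bernstein's inequality, proved along the lines of A.~Joseph's argument
\cite[Ch.~9]{Co}. The estimate of dimensions by Bergman functions in Section
\ref{run} follows \cite{Be1}.

\section{Functions of exponential size and the $\db$-complex}\label{rev}

A \emph{level} consists of a set $I$, a filter on $I$, and a map $k:I\to\N$
tending to infinity along the filter. At a given level we work with families
indexed by $I$ and suppress the index. A statement about families is meant to
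hold on some set of the filter. Objects independent of the index are called
\emph{fixed}. For a family of numbers we put
\[
\ord c=\limsup k^{-1}\log|c| .
\]

Two kinds of levels occur. A \emph{sequential} level is an infinite subset of
$\N$ with the cofinite filter. At a \emph{saturated} level, $I$ has the
cardinality $\cont$ of the continuum and the filter is a countably incomplete
$\cont^+$-good ultrafilter. Such ultrafilters exist \cite[Th.~6.1.4]{CK}, and
$k$ can be given values in any prescribed infinite set. At a saturated level
bounded families of numbers have limits, and the following holds
\cite[Th.~6.1.8]{CK}.
\begin{quote}
(Sat) Let $\Theta$ be a family of non-empty sets and let
$\Theta_\nu\subset\Theta$ be at most $\cont$ families of subsets. If every
family $\theta\in\Theta$ belongs to some $\Theta_\nu$, then finitely many
$\Theta_\nu$ cover $\Theta$.
\end{quote}
We use nothing else about these ultrafilters.

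Let $K$ be the field of quotients of finite sums $\sum c_je^{k\lambda_j}$, with
$c_j\in\C$ and $\lambda_j\in\R$ fixed. On $K$, $\ord$ is a valuation which is
independent of the level. Let $R=\{c\in K;\ \ord c\le0\}$. Tensor products are
over $R$ unless stated otherwise. Since $R$ is a valuation ring, torsion-free
modules are flat, and they are free if finitely generated.

Let $\psi$ be a continuous real function on a complex manifold of dimension
$n$. We denote by $\cO^\psi$ the sheaf whose germs are families $u$ of
holomorphic functions on a fixed neighborhood, with
$\ord\sup|u|e^{-k\psi}<0$ there. We denote by $R_\psi$ the subsheaf of the
constant sheaf $K$ with stalks $\{c;\ \ord c<\psi(x)\}$. We also write
$\cO^\infty$ for the germs of order $<+\infty$, and $R_\infty=K$. These sheaves
are flat, and
\[
R_\psi\otimes R_{\psi'}=R_{\psi+\psi'},\qquad R_\psi\otimes\cO^0=\cO^\psi .
\]
For holomorphic $g$, multiplication by $e^{kg}$ identifies $\cO^\psi$ with
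$\cO^{\psi+\re g}$.

Define $\cL^{\psi,j}$ like $\cO^\psi$, with $(0,j)$-forms $\alpha$ and the
$L^2$ norms of $\alpha$ and $\db\alpha$. By H\"ormander's estimate on small
balls, $\cL^{\psi,\bullet}$ is a resolution of $\cO^\psi$. Its terms are flat,
and they are modules over the fixed smooth functions. So for any sheaf $F$ of
$R$-modules, the compactly supported sections of $F\otimes\cL^{0,\bullet}$
compute $H_c^\bullet(F\otimes\cO^0)$. In particular
$H^j_c(\cO^\infty/\cO^\psi)=0$ means the following, for forms supported in fixed
compact sets and norms in $L^2(e^{-2k\psi})$:
\begin{equation}\label{rev.1}
\begin{array}{l}
\hbox{if }\ord\|\alpha\|<\infty\hbox{ and }\ord\|\db\alpha\|<0,\hbox{ then}\\
\ord\|\alpha-\db\beta\|<0\hbox{ for some $\beta$ with }\ord\|\beta\|<\infty .
\end{array}
\end{equation}

We recall the dual form of H\"ormander's theorem \cite[\S9.1]{CS}. Let $\alpha$
be an $L^2$ form of type $(0,j)$, $j\ge1$, supported in a closed ball
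$B\subset\C^n$. Assume that $\db\alpha=0$ if $j<n$, and that
$\int f\alpha\wedge dz=0$ for all entire $f$ if $j=n$. Then
\begin{equation}\label{rev.2}
\alpha=\db\beta,\qquad {\rm supp\,}\beta\subset B,\qquad
\|\beta\|\le C_B\|\alpha\| .
\end{equation}
In (\ref{rev.1}), apply this first to $\db\alpha$, and then to $\alpha$ minus
the primitive so obtained. This gives, at every level,
\begin{equation}\label{rev.3}
H^j_c(\C^n,\cO^\infty/\cO^0)=0,\qquad j<n .
\end{equation}

Finally let $\psi\le\psi'\le\infty$ and $Z_\lambda=\{\psi\le\lambda<\psi'\}$.
A finite-dimensional $\C$-subspace of $K$ has a basis whose elements have
distinct orders. Hence
\begin{equation}\label{rev.4}
R_{\psi'}/R_\psi\hbox{ is a directed union of finite direct sums of sheaves }
\C_{Z_\lambda}.
\end{equation}
Cohomology with compact supports commutes with directed unions, and
Poincar\'e--Lefschetz duality gives
\begin{equation}\label{rev.5}
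H^j_c(Z_\lambda)=H_{2n-j}(\{\psi'>\lambda\},\{\psi>\lambda\}).
\end{equation}
Homology is taken with complex coefficients from now on. For vanishing
statements this is the same as using $\Q$.

\section{Weyl operators and approximate eigenvectors}\label{weyl}

For $a=(a',a'')\in\C^{2n}$, $n\ge1$, put
$Z_a=a'\cdot z+k^{-1}a''\cdot\partial_z$ and $W(a)=e^{kZ_a}$, so that
\[
W(a)u(z)=e^{k(a'\cdot z+a'\cdot a''/2)}u(z+a'').
\]
With $\sigma(a,b)=a''\cdot b'-a'\cdot b''$ we have
\[
W(a)W(b)=e^{k\sigma(a,b)/2}W(a+b).
\]
The space $\Lambda=\{(2\bar a,-a);\ a\in\C^n\}$ is a real form of $\C^{2n}$ on
which $\sigma$ is purely imaginary.

\begin{lem}\label{bern}
There are $c_0,C_0>0$, depending only on $n$, with the following property. Let
$\rho,\kappa>0$, and let $k$ be large in terms of $\rho,\kappa$. Let $w$ be
holomorphic in the ball $|\gamma|<\rho$ of $\C^{2n}$, with $|w|\le e^{k\kappa}$
and $|w(0)|\ge e^{-k\kappa}$. Then there is a set $G\subset\Lambda$ of at most
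$k^{C_0}$ points, all of norm $<\rho/2$, such that the matrix
\[
{\cal M}(\beta,\alpha)=e^{k\sigma(\beta,\alpha)/2}w(\alpha+\beta),\qquad
\alpha,\beta\in G,
\]
has at least $c_0(k\rho^2)^n$ singular values $\ge e^{-C_0k\kappa}$.
\end{lem}

\begin{proof}
Take a basis $(e_j)$ of $\Lambda$ which is symplectic for $\sigma/i$. Put
$m=[ck\rho^2]$ and $h^2=2\pi/(k(2m+1))$, and let $G_0$ be the set of points
$h\sum m_je_j$ with integers $|m_j|\le m$. Its diameter is $O(\sqrt c\,\rho)$,
and we take $c$ small. The matrix $(e^{k\sigma(\gamma,\alpha)})$ on
$G_0\times G_0$ is $|G_0|^{1/2}$ times a unitary matrix.

If $v\le0$ is subharmonic in the disc of radius $2$, the Riesz representation
gives $\int_{-1}^1v\,dx\ge Cv(0)$. Apply this in each variable to
$\log|w|-k\kappa$. The mean of this function over a small cube in $\Lambda$,
centered at $0$ and of side $\asymp\rho$, is then $\ge-Ck\kappa$. Averaging
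over translates of $G_0$, we find $\gamma_0$ in the cube such that
$|w|\ge e^{-C_1k\kappa}$ at half of the points of $\gamma_0+G_0$.

Let $G=(G_0+G_0)\cup(\gamma_0+G_0+G_0)$. Let $D$ be the number of singular
values of $\cal M$ which are $\ge\eta:=e^{-(C_1+1)k\kappa}$. For
$\alpha,\beta\in G_0$ and $\gamma\in\gamma_0+G_0$, consider
\[
T(\beta,\gamma,\alpha)=e^{k\sigma(\gamma,\alpha)/2}{\cal M}(\beta,\gamma+\alpha)
=e^{k\sigma(\beta,\gamma)/2}{\cal M}(\beta+\gamma,\alpha).
\]
The first expression gives an orthogonal projection $P$ of rank $\le D$, acting
on the variable $\beta$, with $\|T-PT\|_{\ell^2}\le k^C\eta$. The second gives
such a projection $P'$ acting on $\alpha$. Thus $T$ is within $2k^C\eta$ of
$PP'T$, which has rank $\le D^2$ as a matrix with rows indexed by $\gamma$. But
\[
T(-\alpha,\gamma,\alpha)=e^{k\sigma(\gamma,\alpha)}w(\gamma)
\]
has at least $|G_0|/2$ singular values $\ge e^{-C_1k\kappa}$. Hence
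$D^2\ge(2m+1)^{2n}/2$.
\end{proof}

For the rest of the section we fix a saturated level and consider families $u$
of entire maps $\C^n\to\C^r$. We call $u$ \emph{tempered} if its supremum on
each fixed compact set has order $<\infty$. A family of seminorms $p$ is
\emph{tempered} if $p(u)\le e^{Ck}\sup_{|z|\le C}|u|$ for a fixed $C$.

A \emph{lattice} is an additive group $\cB$ of such families $u$ with two
properties:
\begin{itemize}
\item it is a union of at most $\cont$ sets $\{u;\ \ord p(u)<0\}$, with $p$
tempered;
\item it is stable under $W(a)$ for every family $a$ tending to $0$.
\end{itemize}
Call a tempered $p$ \emph{adapted} if $\{\ord p<0\}\subset\cB$, and put
\[
|u|_\cB=\inf_{p\ {\rm adapted}}\ord p(u).
\]
Then $|u|_\cB<\lambda$ if and only if $u\in e^{k\lambda}\cB$, and
$|u+v|_\cB\le\max(|u|_\cB,|v|_\cB)$. If $p$ and $p'$ are adapted, so is the
smaller seminorm $\inf_v\,(p(v)+p'(u-v))$.

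\begin{lem}\label{unif}
(i) Let $u_\theta$ depend on $\theta\in\Theta$, and assume that
$|u_\theta|_\cB<\lambda$ for every family $\theta$. Then
$\ord\sup_\theta p(u_\theta)<\lambda$ for some adapted $p$. In particular
$|\int u_\theta\,d\mu|_\cB<\lambda$ if the mass of $\mu$ has order $\le0$.

(ii) Let $u$ be tempered and put $f(a)=|W(a)u|_\cB$ for fixed $a$. Then
$f<+\infty$, $f$ is upper semicontinuous, and $|W(a)u|_\cB=f(\lim a)$ for every
bounded family $a$.
\end{lem}

\begin{proof}
For (i), apply (Sat) to the sets
$\{\theta;\ p(u_\theta)\le e^{k(\lambda-1/m)}\}$, where $m\in\N$ and $p$ runs
over the seminorms defining $\cB$. The last assertion of (ii) follows from the
second property of a lattice. If $f(a_0)<\lambda$, every family $a$ in the unit
ball around $a_0$ therefore lies in a set $\{|a-a_0|\ge1/m\}$ or in a set
$\{p(W(a)u)\le e^{k(\lambda-1/m)}\}$. By (Sat), $f<\lambda$ near $a_0$.
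\end{proof}

\begin{prop}\label{nonconvex}
For tempered $u$, the function $f(a)=|W(a)u|_\cB$ cannot be finite and convex
in a neighborhood of $0$.
\end{prop}

\begin{proof}
Identify $\C^{2n}$ with the Euclidean space $\R^{4n}$ and write
$\re\sigma(b,a)=2\langle Jb,a\rangle$, with $J$ antisymmetric and invertible.
Suppose that $f$ is finite and convex near $\{|a|\le4r_0\}$. By Alexandrov's
theorem it has a second order Taylor expansion almost everywhere. So there is a
set $\Gamma\subset\{|x|\le r_0\}$ of positive measure such that, for all large
$A$,
\begin{equation}\label{w.1}
f(y)\le f(x)+\langle\nabla f(x),y-x\rangle+A|y-x|^2,\qquad
x\in\Gamma,\ |y|\le4r_0 .
\end{equation}
For $x\in\Gamma$ define $a=a(x)$ and $b=b(x)$ by
\begin{equation}\label{w.2}
a+b=x,\qquad \nabla f(x)+Jb=4Aa .
\end{equation}
Thus $a=(4A+J)^{-1}(\nabla f(x)+Jx)$. We fix $A$ so large that $|a|\le r_0$ and
$|\nabla f|\le Ar_0$ on $\Gamma$.

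Let $x,x'\in\Gamma$ and $e=\nabla f(x)-\nabla f(x')$. At $y=x-e/2A$, compare
(\ref{w.1}) with the supporting plane at $x'$. This gives
\[
|e|^2\le4A\langle e,x-x'\rangle=4A\langle e+J(x-x'),x-x'\rangle
\le C|a(x)-a(x')|\,|x-x'| .
\]
Since also $|x-x'|\le C|a(x)-a(x')|+C|e|$, we get $|x-x'|\le C|a(x)-a(x')|$.
So for fixed $N$ and small $\rho$ there are at least $c(N\rho)^{-4n}$ points
$x_\nu\in\Gamma$ for which the $a_\nu=a(x_\nu)$ are $N\rho$-separated. Write
$b_\nu=b(x_\nu)$. The constants below are independent of $N$ and $\rho$.

Fix an adapted $p_0$. By Lemma \ref{unif} there is an adapted $p\le p_0$ with
$p(W(y)u)\le e^{k(f(y)+\rho^2)}$ for all $|y|\le4r_0$. Choose linear forms
$\xi_\nu$ with $|\xi_\nu|\le p$ and $\xi_\nu(W(x_\nu)u)=p(W(x_\nu)u)$. The last
number has order $\ge f(x_\nu)$. Let $\ell_\nu$ be the complex linear form with
real part $\langle\nabla f(x_\nu),\cdot\rangle$, and put
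\[
w_\nu(\gamma)=e^{-k(f(x_\nu)+\ell_\nu(\gamma))}\,\xi_\nu(W(x_\nu+\gamma)u).
\]
By (\ref{w.1}), Lemma \ref{bern} applies to $w_\nu$ with $\kappa=(A+1)\rho^2$.
It gives a set $G_\nu$ and a matrix ${\cal M}_\nu$.

Form the matrix with rows $(\nu,\beta)$, $\beta\in G_\nu$, with columns
$(\mu,\alpha)$, $\alpha\in G_\mu$, and with entries
\begin{equation}\label{w.3}
e^{-k(\psi_\nu(\beta)+2A|a_\mu+\alpha|^2)}\,
\xi_\nu\big(W(b_\nu+\beta)W(a_\mu+\alpha)u\big),
\end{equation}
where
\[
\psi_\nu(\beta)=f(x_\nu)+\langle\nabla f(x_\nu),\beta\rangle
+\langle J(b_\nu+\beta),a_\nu\rangle-2A|a_\nu|^2 .
\]
Put $h=a_\mu+\alpha-a_\nu$. By (\ref{w.1}) and (\ref{w.2}), $k^{-1}$ times the
logarithm of the modulus of (\ref{w.3}) is at most
\[
\rho^2+A|\beta+h|^2+\langle J\beta,h\rangle-2A|h|^2\le C\rho^2-A|h|^2/2 .
\]
Again by (\ref{w.2}), the diagonal block $\mu=\nu$ is ${\cal M}_\nu$, with its
rows multiplied by numbers of modulus $1$ and its columns by numbers of modulus
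$e^{-2Ak|\alpha|^2}$. It thus has $c_0(k\rho^2)^n$ singular values
$\ge e^{-C_1k\rho^2}$. Off the diagonal blocks $|h|\ge(N-1)\rho$, and the size
of the matrix is polynomial in $k$. We fix $N$ so large that the off-diagonal
part has norm $\le e^{-2C_1k\rho^2}$. The matrix (\ref{w.3}) then has at least
\begin{equation}\label{w.4}
cc_0N^{-4n}\rho^{-2n}k^n
\end{equation}
singular values $\ge\frac12e^{-C_1k\rho^2}$.

On the other hand $u$ is tempered, $|\xi_\nu|\le p_0$, and the exponents in
(\ref{w.3}) are $O(k)$ uniformly in $\rho$. So there is $C_2$ such that
replacing each $W(a_\mu+\alpha)u$ by its Taylor polynomial of degree $C_2k$
changes the entries by at most $e^{-k}$. The new matrix has rank $\le C_3k^n$.
This contradicts (\ref{w.4}) when $\rho$ is small.
\end{proof}

\begin{prop}\label{eigen}
Let $\cB\subset\cZ$ be lattices such that $\cZ\setminus\cB$ contains a tempered
element, and let ${\cal D}\subset\C^{2n}$ be dense. Then there are
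$b\in{\cal D}$, a bounded family $x$ of complex numbers and
$v\in\cZ\setminus\cB$ with $(Z_b-x)v\in\cB$.
\end{prop}

\begin{proof}
Normalize the tempered element $u$ so that $|u|_\cB=0>|u|_\cZ$. By Lemma
\ref{unif} there are $\epsilon>0$ and an open ball around $0$ on which
$|W(a)u|_\cZ<-3\epsilon$ and $f(a)=|W(a)u|_\cB<\epsilon$. The bounded function
$\tilde f=\max(f,-\epsilon)$ is not midpoint convex on this ball. Otherwise it
would be convex and continuous, hence equal to $f$ near $0$, against
Proposition \ref{nonconvex}. So for some $a,b$ with $a\pm b$ in the ball,
\[
f(a)>\mu:=\tfrac12(\tilde f(a+b)+\tilde f(a-b))\ge-\epsilon .
\]
By upper semicontinuity we may take $b\in{\cal D}$. Put
\[
x_0=\tfrac12(\tilde f(a+b)-\tilde f(a-b)),\qquad U(t)=e^{-ktx_0}W(a+tb)u .
\]
Then $|U(\pm1)|_\cB\le\mu<|U(0)|_\cB$, and $|U(t)|_\cZ<-2\epsilon$ for
$t\in[-1,1]$. Moreover $U'=k(Z_b-x_1)U$ with $x_1=x_0+\sigma(b,a)/2$. For real
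$y$ let
\[
v_y=\int_{-1}^1e^{-ikty}U(t)\,dt .
\]
We have $|v_y|_\cZ<\mu$, and integration by parts gives
$|(Z_b-x_1-iy)v_y|_\cB\le\mu$.

Let $\gamma_\pm$ be the upper and lower unit half circles from $-1$ to $1$. By
Cauchy's formula,
\[
U(0)=\frac k{2\pi}\int_{-Y}^Yv_y\,dy
-\int_{\gamma_+}\frac{e^{iktY}U(t)}{2\pi it}\,dt
+\int_{\gamma_-}\frac{e^{-iktY}U(t)}{2\pi it}\,dt .
\]
Choose $\mu'$ with $\mu<\mu'<f(a)$. The function $|U(t)|_\cB$ is bounded above
on the unit circle and is $<\mu'$ near $\pm1$. For a large fixed $Y$, the last
two integrals therefore lie in $e^{k\mu'}\cB$, by Lemma \ref{unif}. Hence the
first one does not. By the same lemma, $|v_y|_\cB\ge\mu'$ for some family
$y\in[-Y,Y]$. Take $v=e^{-k\mu'}v_y$ and $x=x_1+iy$.
\end{proof}

\section{Vanishing modulo exponentially small terms}\label{van}

Call a sheaf \emph{small} if it has at most $\cont$ sections over each open
set. Since $\cont^{\aleph_0}=\cont$, this property passes to quotients and to
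tensor products. It also passes to direct images with proper supports.

\begin{thm}\label{vanish}
Let $F$ be a bounded complex of small sheaves of $R$-modules on $\C^n$, with
torsion stalks, and let $j$ be an integer. Let $\cal G$ be a non-empty Zariski
open set of quadratic forms. Assume that
\[
H^j_c(\C^n,F\otimes R_{\re g})=0
\]
for every polynomial $g$ of degree $\le2$ whose quadratic part lies in
$\cal G$. Then $H^j_c(\C^n,F\otimes\cO^0)=0$ at every saturated level.
\end{thm}

\begin{proof}
For $n=0$ this holds because $\cO^0=R_0\otimes\cO^0$ is flat. Let $n\ge1$ and
assume the theorem in dimension $n-1$. Tensoring $F$ over $\C$ with the smooth
de Rham complex, we may assume that its terms are modules over the smooth
functions. Then $H=H^j_c(F\otimes\cO^0)$ is computed by sections with compact
support.

\smallskip\noindent{\it Step 1: $H$ has no eigenvectors.}
Let $\cal D$ be the set of $b$ with $b''\ne0$ such that
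$b'\cdot z=b''\cdot\partial G(z)$ for some $G\in{\cal G}$. It is dense. Take
$b\in{\cal D}$ and a bounded family $x$. Choose a linear form $\ell$ with
$\ell(b'')=1$, and put $g=G-x\ell$ and $g_0=\lim g$. Then
\[
Z_b-x=e^{-kg}\circ k^{-1}b''\cdot\partial\circ e^{kg}.
\]
This is an endomorphism of $\cO^0$. It is surjective, as one sees by
integrating in a ball on which $\re g_0$ oscillates little. If
$\pi:\C^n\to\C^n/\C b''$ is the projection, its kernel is isomorphic to
$R_{\re g_0}\otimes\pi^{-1}\cO^0$.

Put $F'=\pi_!(F\otimes R_{\re g_0})$, a bounded complex of small sheaves with
torsion stalks. The projection formula \cite[Prop.~2.6.6]{KS} gives
\[
H^j_c(F'\otimes E)=H^j_c(F\otimes R_{\re g_0}\otimes\pi^{-1}E)
\]
for flat $E$. With $E=R_{\re g'}$, this shows that $F'$ satisfies the
hypothesis, for the set $\{G';\ G+G'\circ\pi\in{\cal G}\}$, which contains $0$.
By induction the groups above vanish for $E=\cO^0$. The long exact sequence now
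shows that $Z_b-x$ is injective on $H$.

\smallskip\noindent{\it Step 2: a non-zero class gives two lattices.}
By a partition of unity, a class in $H$ is represented by a sum
$\sum_1^rf_i\otimes u_i$. Here $f_i$ is a section of $F^j$ with compact support
in a ball $B_i$, and $u_i$ is a section of $\cO^0$ near $\overline B_i$. Some
$e^{-Ck}$ annihilates all $f_i$, so we may replace the $u_i$ by Taylor
polynomials of degree $O(k)$. Then $u=(u_i)$ is tempered.

Keep the $f_i$ fixed. Let $\cZ$ consist of all families $u$ of entire maps such
that $u_i$ is a section of $\cO^0$ near $\overline B_i$ and
$\sum df_i\otimes u_i=0$. Let $\cB\subset\cZ$ consist of those for which
$\sum f_i\otimes u_i$ is exact. Both are groups. They are stable under $W(a)$
for $a\to0$, since this operator is then an endomorphism of $\cO^0$.

At a point $z$, only the indices with $z\in B_i$ matter. By flatness,
$\sum df_i\otimes u_i$ vanishes at $z$ exactly when $(u_i)\in N\cdot\cO^0_z$
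for a finitely generated module $N$ of relations between the germs $df_i$. As
these germs are torsion, we may take $N$ of maximal rank. It is then the image
of a square matrix $P$ which is invertible over $K$. The condition becomes
$\ord\sup_D|P^{-1}u|<0$, for a small ball $D$ on which the relations hold.

By compactness, membership in $\cZ$ is witnessed by finitely many such
conditions, together with the bounds on the $u_i$. They combine into one
condition $\ord p(u)<0$ with $p$ tempered, and there are at most $\cont$
choices of $p$. Membership in $\cB$ involves in addition an identity
$\sum f_i\otimes u_i=\sum df'_l\otimes u'_l$. In the same way, it is witnessed
by a condition $\ord p'(u,u')<0$, and we take $p(u)=\inf_{u'}p'(u,u')$. Since
$F$ is small, there are again at most $\cont$ choices. Thus $\cZ$ and $\cB$ are
lattices.

If $H\ne0$, Proposition \ref{eigen} gives a non-zero class annihilated by some
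$Z_b-x$ with $b\in{\cal D}$. This contradicts Step 1.
\end{proof}

\section{Change of the large parameter}\label{par}

We now apply Theorem \ref{vanish} to a sheaf which is itself made of
holomorphic functions, at another level. Fix a sequential level, with sheaves
$\cO_1^\psi$, and a saturated level, with sheaves $\cO^\psi$. The sheaf
${\cal Q}=\cO_1^\infty/\cO_1^0$ is small, has torsion stalks and contains
$K/R_0$.

\begin{lem}\label{inj}
The induced map
$H^n_c(\C^n,\cO^\infty/\cO^0)\to H^n_c(\C^n,{\cal Q}\otimes\cO^0)$ is
injective.
\end{lem}

\begin{proof}
Let $F={\cal Q}/(K/R_0)$. We must show $H^{n-1}_c(F\otimes\cO^0)=0$. By Theorem
\ref{vanish} it suffices to show $H^{n-1}_c(F\otimes R_\psi)=0$ for
$\psi=\re g$, when the quadratic part of $g$ is non-degenerate. After an affine
change of variables and the removal of a constant, $g=\sum z_j^2$ and
$\psi=|x|^2-|y|^2$, where $z=x+iy$. By (\ref{rev.3}),
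$H^{n-1}_c({\cal Q}\otimes R_\psi)=0$. It remains to prove that
\begin{equation}\label{p.1}
H^n_c(K/R_\psi)\to H^n_c(\cO_1^\infty/\cO_1^\psi)
\end{equation}
is injective.

The projection of $\{\psi\le\lambda\}$ to the $y$-space is proper, with convex
fibers. For $\lambda<0$ its image is the complement of an open ball, so
$H^\bullet_c(\{\psi\le\lambda\})=0$. For $\lambda\ge0$ its image is $\R^n$, so
$H^n_c(\{\psi\le\lambda\})$ is spanned by an $n$-form $\theta(y)$ with compact
support and integral $1$. By (\ref{rev.4}), a non-zero class on the left of
(\ref{p.1}) is represented by $c\chi(x)\theta(y)$. Here $c\in K$ has
$\ord c\ge0$, and $\chi$ is a cutoff equal to $1$ on a large ball.

The integral $\int\alpha\wedge e^{-kg}dz$ is defined on the right of
(\ref{p.1}), modulo numbers of negative order. On our class its value is
\[
\pm c\int\theta(y)\int e^{-kg(x+iy)}dx=\pm c\,(\pi/k)^{n/2},
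\]
which has order $\ge0$.
\end{proof}

Consider finitely many inequalities for an unknown $v=(v_1,\dots,v_r)$:
\begin{equation}\label{p.2}
|c_i\cdot v-y_ie^{kg}|\le e^{k\phi_i}.
\end{equation}
Here $c_i\in\C^r$, $y_i\in\C$, the polynomial $g$ and the continuous functions
$\phi_i$ are independent of $k$. Let $D_1,\dots,D_r\subset\C^n$ be convex open
sets. Let $U_i$ be open and contained in $D_l$ whenever $c_{il}\ne0$, and let
$Y_i\subset U_i$ be compact.

\begin{thm}\label{transfer}
Assume that for infinitely many $k$ there are $v_l\in\cO(D_l)$, with
$|v_l|\le e^{Ck}$, which satisfy the $i$-th inequality (\ref{p.2}) on $U_i$ for
every $i$. Let $\epsilon>0$. Then for all large $k$ there are entire functions
which satisfy it on $Y_i$, with $\phi_i+\epsilon$ in place of $\phi_i$, for
every $i$.
\end{thm}

\begin{proof}
Shrink the $D_l$ and $U_i$ to bounded sets and divide by $e^{kg}$, so that
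$g=0$. Covering $Y_i$ by small sets, we may assume that $\phi_i=\lambda_i$ is
constant. A bounded holomorphic function on a convex open set is approximated
on compact subsets by polynomials at a geometric rate (Bernstein--Walsh). After
shrinking the $U_i$ again, we may thus take $v$ entire and tempered, at the
sequential level given by the hypothesis. Then $w_i=y_i-c_i\cdot v$ has order
$\le\lambda_i$ on $U_i$.

Suppose that the conclusion fails for infinitely many $k$, and take a saturated
level with values in this set. The Hahn--Banach theorem gives measures $\nu_i$
on $Y_i$, of mass $\le e^{-k(\lambda_i+\epsilon)}$, such that $\sum c_i\nu_i$
annihilates all entire functions and $|\sum y_i\int\nu_i|\ge1$. Convolution
with a fixed radial bump function turns them into $(0,n)$-forms $\alpha_i$,
supported in fixed compact subsets of $U_i$, with the same action on entire
functions. We have $\ord\|\alpha_i\|\le-\lambda_i-\epsilon$. By (\ref{rev.2}),
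$\sum_ic_{il}\alpha_i=\db\beta_l$, where $\beta_l$ has order $<\infty$ and
support in a fixed ball.

Put $\alpha=\sum y_i\alpha_i$. In the complex
\[
{\cal Q}\otimes\cL^{0,\bullet}
=(\cO_1^\infty\otimes\cL^{\infty,\bullet})/(\cO_1^0\otimes\cL^{0,\bullet})
\]
we have
\[
1\otimes\alpha=\sum_iw_i\otimes\alpha_i+\db\sum_lv_l\otimes\beta_l ,
\]
and each $w_i\otimes\alpha_i$ is zero, since the two orders have negative sum.
By Lemma \ref{inj}, $\alpha$ vanishes in $H^n_c(\cO^\infty/\cO^0)$. Hence
$\ord\int\alpha\wedge dz<0$, a contradiction.
\end{proof}

\section{Approximate and exact cocycles}\label{run}

Let $\pi:\Omega\to\C^n$ be a Riemann domain, that is, a local biholomorphism.
Manifolds are Hausdorff and second countable. Take a locally finite cover by
sets $V_0,V_1,\ldots\Subset\Omega$ which $\pi$ maps bijectively onto balls.
Each non-empty intersection $V_s$ is identified with the corresponding
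intersection of balls. The \v Cech complex $C^p=\prod_s\cO(V_s)$ computes
$H^p(\Omega,\cO)$, and its differential $\delta$ has constant coefficients.

Let $B^m_s$ be the intersection of the closed concentric balls whose radii are
multiplied by $m/(m+1)$. Let $\|u\|_m$ be the maximum of $\sup_{B^m_s}|u_s|$
over the simplices $s$ with vertices $\le m$. A cochain is \emph{entire} if its
components are entire functions. Such cochains are dense. For a fixed $p$, let
$\cS_m=\cS_m(k)$ be the set of entire $p$-cochains with
\[
\|u\|_m\le1,\qquad\|\delta u\|_m\le e^{-mk}.
\]
The next result requires no hypothesis on $\Omega$.

\begin{thm}\label{runge}
For every $m_0$ there is $m_1$ such that, for all large $k$ and all
$u\in\cS_{m_1}(k)$, there is $v\in C^p$ with $\delta v=0$ and
$\|u-v\|_{m_0}\le2e^{-k/2}$.
\end{thm}

It is obtained by iterating the following statement.

\begin{prop}\label{step}
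For every $m_0$ there is $m_1=m_1(m_0)>m_0$ with the following property. For
every $m$ there is an integer $A$ such that, for every $N$, all large $k$ and
all $u\in\cS_{m_1}(k)$, there is an entire cochain $v$ with
\[
\|u-v\|_{m_0}\le e^{-k},\qquad\|v\|_m\le e^{Ak},\qquad
\|\delta v\|_m\le e^{-Nk}.
\]
\end{prop}

\subsection{Convex bodies in Bargmann spaces}

After a dilation of $\C^n$, the sets $B_s^{m_0}$ which occur in
$\|\cdot\|_{m_0}$ are covered by unit balls $B(z_j,1)$, $1\le j\le r$, where
the $j$-th ball serves a simplex $s(j)$ and
$B(z_j,17)\subset B^{m_0+1}_{s(j)}$. Let $\cH_j$ be the space of entire
functions in $L^2(e^{-2k|z-z_j|^2})$, and let $\cH=\bigoplus\cH_j$.

Define $\Phi u\in\cH$ by taking for $(\Phi u)_j$ the Taylor polynomial of
$u_{s(j)}$ at $z_j$ of degree $32k$. If $\|u\|_{m_0+1}\le1$, Cauchy's
inequalities give
\begin{equation}\label{r.1}
\begin{array}{ll}
|(\Phi u)_j-u_{s(j)}|\le e^{-16k}&\hbox{on }B(z_j,8),\\
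|(\Phi u)_j|\le Ck\,e^{k|z-z_j|^2/2}&\hbox{on }\C^n .
\end{array}
\end{equation}
For $a\in\C^n$ put $T_a=W(2\bar a,-a)$. It acts on entire cochains and commutes
with $\delta$. On $\cH_j$ it is $e^{2k\re\bar a\cdot z_j}$ times a unitary
operator. Let $M=2\max|z_j|+5$.

For $m>m_0$, let $Q_m\subset\cH$ be the closed absolutely convex hull of the
ball of radius $e^{-4k}$ and of all $e^{-kM|a|}T_a\Phi u$, with $u\in\cS_m$ and
$a\in\C^n$. The $Q_m$ decrease with $m$, and $T_aQ_m\subset e^{kM|a|}Q_m$.
Every element of $Q_m$ is a finite sum
\begin{equation}\label{r.2}
h+\sum_l\lambda_le^{-kM|a_l|}T_{a_l}\Phi u_l,
\end{equation}
with $\|h\|\le2e^{-4k}$, $\sum|\lambda_l|\le1$, $|a_l|\le1$ and $u_l\in\cS_m$.
Put
\[
Q^j_m=\{w_j;\ w\in Q_m,\ w_1=\dots=w_{j-1}=0\}\subset\cH_j .
\]
This set lies between the balls of radii $e^{-4k}$ and $k^C$, and
\begin{equation}\label{r.3}
T_aQ^j_m\subset e^{kM|a|}Q^j_m .
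\end{equation}

By (\ref{r.1}) and (\ref{r.2}), an element of $Q^j_m$ has norm $O(e^{-4k})$
outside $B(z_j,4)$. For a suitable constant $D$, it is also within $O(e^{-4k})$
of the space $\cal P$ of polynomials of degree $\le Dk$. By John's theorem,
$Q^j_m\cap{\cal P}$ lies between an ellipsoid and $k^C$ times this ellipsoid.
Let $s_l$ be its semi-axes. For $0<\tau<4$ put
\[
n_m(\tau)=\#\{l;\ s_l\ge e^{-k\tau}\},
\]
\[
d^j_m(k)=k^{-n-1}\sum_l\log(e^{4k}s_l)=k^{-n}\int_0^4n_m(\tau)\,d\tau+o(1).
\]
In the next two proofs we write the formulas for $z_j=0$. In general one uses
the operators $T_a$ centered at $z_j$, which differ from ours by scalar factors
of size $e^{O(k|a|)}$.

\begin{lem}\label{volume}
For $m\ge m_0+3$ we have $\limsup_kd^j_m(k)\le\liminf_kd^j_{m-2}(k)$.
\end{lem}

\begin{proof}
By Fatou's lemma it suffices to prove, for $\tau<\tau'<4$, that
\[
\limsup k^{-n}n_m(\tau)\le\liminf k^{-n}n_{m-2}(\tau').
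\]
Choose $\tau<\tau_1<\tau_2<\tau_3<\tau_4<\tau'$, and put $g_x=T_x1$.

\smallskip\noindent{\it The upper bound.}
Let $V$ be the span of the axes with $s_l\ge e^{-k\tau}$. Let $b_k(x)$ be the
maximum of $|v(x)|^2e^{-2k|x|^2}$ over the unit vectors $v\in V$. Then
$b_k\le(2k/\pi)^n$ and $\int b_k=n_m(\tau)$, and the integral over $|x|>4$
tends to $0$. Let $E$ be the set of $x$ with $|x|\le4$ and
$\limsup k^{-n}b_k(x)>0$. By Fatou's lemma,
\[
\limsup k^{-n}n_m(\tau)\le(2/\pi)^n{\rm vol\,}E .
\]

Let $x\in E$. For infinitely many $k$ there is a unit vector $v\in V$ with
$|v(x)|e^{-k|x|^2}\ge1$. The mean value property gives
\[
\int e^{-k|a|^2}T_xT_aT_x^{-1}v\,da=(\pi/2k)^n\,v(x)e^{-k|x|^2}g_x ,
\]
and $T_xT_aT_x^{-1}$ is $T_a$ times a number of modulus $1$. Restrict the
integral to a small fixed ball and use (\ref{r.3}). For some $\gamma$ with
$0<\gamma<\min(1,4-\tau')$, and for infinitely many $k$, we obtain
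\begin{equation}\label{r.4}
w\in e^{k\tau_1}Q_m,\qquad w_1=\dots=w_{j-1}=0,\qquad
\|w_j-g_x\|\le e^{-k\gamma}.
\end{equation}

\smallskip\noindent{\it Passage to all large $k$.}
Given $\epsilon>0$, we have $T_a\cS_m\subset e^{\epsilon k}\cS_{m-1}$ for small
$a$. In the expression (\ref{r.2}) for $w$, group the $a_l$ around the points
$b$ of a sufficiently fine fixed net in the unit ball. This gives cochains
\[
v_b\in e^{k(\tau_2-M|b|)}\,T_b\cS_{m-1}
\]
whose sum $v$ satisfies, by (\ref{r.1}) and (\ref{r.4}),
\[
\begin{array}{ll}
|v_{s(i)}|\le e^{k(|z-z_i|^2+\tau_2-4)}&\hbox{on }B(z_i,6),\ i<j,\\
|v_{s(j)}-g_x|\le e^{k(|z|^2-\gamma/2)}&\hbox{on }B(0,6).
\end{array}
\]
These conditions on the $v_b$ form a finite system of the type (\ref{p.2}). By
Theorem \ref{transfer} they can be met for all large $k$, with $m-2$ in place
of $m-1$, with radius $5$ in place of $6$, and with an arbitrarily small
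increase of the exponents.

For the new $v_b$, consider $\sum_bT_b\Phi T_b^{-1}v_b$. By (\ref{r.1}), its
components of index $i<j$ have norm $o(e^{k(\tau_3-4)})$. They can be removed
by using the ball contained in $Q_{m-2}$. Hence for all large $k$ there is
\[
w^x\in e^{k\tau_3}Q^j_{m-2}\quad\hbox{with}\quad\|w^x-g_x\|\le e^{-k\gamma/3}.
\]

\smallskip\noindent{\it The lower bound.}
By (\ref{r.3}) the same holds near $x$, with $\tau_4$ in place of $\tau_3$. It
therefore holds uniformly on a given compact set $E_0\subset E$, with $w^x$
piecewise continuous in $x$. The operator
\[
\Psi h=(2k/\pi)^{2n}\int_{E_0}(h,g_x)\,w^x\,dx
\]
maps the unit ball into $k^Ce^{k\tau_4}Q^j_{m-2}$. It is exponentially close to
the Toeplitz operator with symbol $1_{E_0}$. The latter lies between $0$ and
$1$, and both it and its square have trace $(2k/\pi)^n({\rm vol\,}E_0+o(1))$.
So it has that many eigenvalues $\ge1/2$. Projecting onto $\cal P$, we get
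$n_{m-2}(\tau')\ge(2k/\pi)^n({\rm vol\,}E_0-o(1))$.
\end{proof}

\begin{lem}\label{gap}
There is $c>0$ such that, for $m\ge m_1>m_0$ and large $k$, either
$Q^j_{m_1}\subset e^{k/r}Q^j_m$ or $d^j_{m_1}(k)-d^j_m(k)\ge c$.
\end{lem}

\begin{proof}
Let $\lambda$ be the least number with $Q^j_{m_1}\subset\lambda Q^j_m$, and
suppose that $\lambda>e^{k/r}$. There are $v\in Q^j_{m_1}\cap{\cal P}$ and a
linear form $\xi$, bounded by $1$ on $Q^j_m$, with $|\xi(v)|\ge\lambda/C$. Put
$w(\gamma)=\lambda^{-1}\xi(W(\gamma)v)$.

By (\ref{r.3}), $|w(\gamma)|\le e^{Ck|\gamma|}$ on $\Lambda$. Since
$\|\xi\|\le e^{4k}$ and $v\in{\cal P}$, also $|w|\le e^{Ck}$ on the unit ball
of $\C^{2n}$. Apply the two-constants theorem on the complexifications of the
real lines in $\Lambda$. It gives $|w|\le e^{k\kappa}$ for $|\gamma|<\rho$,
where $\kappa\to0$ as $\rho\to0$.

The matrix of Lemma \ref{bern} is $\lambda^{-1}\xi(W(\beta)W(\alpha)v)$. Here
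$W(\alpha)v\in e^{Ck\rho}Q^j_{m_1}$, and $|\xi\circ W(\beta)|\le e^{Ck\rho}$ on
$Q^j_m$. Fix $\rho$ small, independently of $m$ and $m_1$. We obtain a subspace
of dimension $\ge c_0(k\rho^2)^n$ on which the norm defined by $Q^j_m$ is at
least $e^{k/2r}$ times the norm defined by $Q^j_{m_1}$. Projection onto
$\cal P$ preserves this up to a constant factor. Since
$Q^j_m\subset Q^j_{m_1}$, comparing the volumes of the two ellipsoids proves
the lemma.
\end{proof}

\subsection{Proof of the approximation theorem}

\begin{proof}[Proof of Proposition \ref{step}]
The numbers $\limsup_kd^j_m(k)$ are $\ge0$ and decrease with $m$. By Lemma
\ref{volume} there is therefore $m_1$ with
$\limsup_k(d^j_{m_1}-d^j_{m'})<c$ for all $j$ and all $m'\ge m_1$. By Lemma
\ref{gap}, $Q^j_{m_1}\subset e^{k/r}Q^j_{m'}$ for large $k$. Removing the
components one after the other, we get
\[
Q_{m_1}\subset2^re^kQ_{m'} .
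\]
So for $u\in\cS_{m_1}$, $\Phi u$ has the form (\ref{r.2}) with
$u_l\in\cS_{m'}$, $\|h\|\le Ce^{-3k}$ and $\sum|\lambda_l|\le Ce^k$.

In $T_a$, replace the translation $e^{-a\cdot\partial}$ by its Taylor
polynomial of degree $2k$. This gives a differential operator $T'_a$ which
commutes with $\delta$. By Cauchy's inequalities,
$\|T'_af\|_m\le e^{C_mk}\|f\|_{m+1}$ for $|a|\le1$. Put
\[
v=\sum\lambda_le^{-kM|a_l|}T'_{a_l}u_l .
\]
On $B(z_j,1)$, the $s(j)$-component of
$e^{-kM|a_l|}(T_{a_l}-T'_{a_l})u_l$ is $O(16^{-2k})$, and
$|h_j|\le k^Ce^{-2k}$. With (\ref{r.1}) this gives $\|u-v\|_{m_0}\le e^{-k}$.
The two other bounds hold with $A\ge C_m+2$ and $m'>m+A+N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{runge}]
We construct integers $j_l,k_l$ and cochains
\[
u_l\in e^{k_l/2}\cS_{m_1(j_l)}(k_l),
\]
starting from $j_0=m_0$, $k_0=k$, $u_0=u$. Given $j_{l+1}\in\{j_l,j_l+1\}$,
apply Proposition \ref{step} with $j_l$ in place of $m_0$, with
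$m=m_1(j_{l+1})$ and with $N=(2A+2)m$. It gives $u_{l+1}$ with
\[
k_{l+1}=(2A+2)k_l,\qquad\|u_{l+1}-u_l\|_{j_l}\le e^{-k_l/2}.
\]
This step is possible when $k_l$ exceeds a threshold $\kappa(j_l,j_{l+1})$. We
assume $k>\kappa(m_0,m_0)$. We increase $j_l$ as soon as $k_l$ exceeds both
$\kappa(j_l,j_l+1)$ and $\kappa(j_l+1,j_l+1)$. Then every step is possible and
$j_l\to\infty$. The $u_l$ converge in $C^p$ to the required cocycle.
\end{proof}

\section{The global vanishing theorems}\label{gl}

\subsection{Domains}

For a local biholomorphism $\pi:\Omega\to S$ and $U\subset S$, we write
$\Omega_U=\pi^{-1}(U)$. The topological condition is sufficient in each degree
separately.

\begin{thm}\label{single}
Let $\Omega$ be a Riemann domain over $\C^n$ and let $1\le q\le n$. If
\[
H_{n+q}(\Omega,\Omega_{\{\re g>0\}})=0
\]
for every polynomial $g$ of degree $\le2$, then $H^q(\Omega,\cO)=0$.
\end{thm}

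\begin{proof}
By (\ref{rev.4}) and (\ref{rev.5}), Theorem \ref{vanish} applies to
$F=\pi_!(K/R_0)$ with $j=n-q$. So
$H^{n-q}_c(\Omega,\cO^\infty/\cO^0)=0$ at every saturated level.

Let $f$ be a smooth closed $(0,q)$-form, let $Y\subset\Omega$ be compact and
let $N>0$. We claim that for all large $k$ there is a smooth form $u$ with
\begin{equation}\label{g.1}
\|u\|_{L^2(Y)}\le e^{k/8},\qquad\|\db u-f\|_{L^2(Y)}\le e^{-Nk}.
\end{equation}
Otherwise the Hahn--Banach theorem gives, for infinitely many $k$, a
$(0,n-q)$-form $\alpha$ supported in $Y$ with
\[
\|\alpha\|\le Ce^{Nk},\qquad\|\db\alpha\|\le Ce^{-k/8},\qquad
\Big|\int f\wedge\alpha\wedge dz\Big|\ge1 .
\]
At a saturated level with values in this set, (\ref{rev.1}) shows that the
integral has negative order. This proves the claim.

Let $P$ be the Bergman projection and $G$ the canonical $L^2$ solution operator
of $\db$, on each $V_s$. With suitable signs, $u\mapsto\pm P(\delta G)^pu$ is a
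map of complexes from $(0,p)$-forms to $C^p$. It induces the Dolbeault
isomorphism and is continuous for the $L^2_{\rm loc}$ topology. Let $\check f$
be the image of $f$.

Fix $m_0$ and take $m_1$ from Theorem \ref{runge}, with $p=q-1$. By
(\ref{g.1}) there are entire cochains $u^{(k)}$ with
\[
\|u^{(k)}\|_{m_1}\le Ce^{k/8},\qquad
\|\delta u^{(k)}-\check f\|_{m_1}\le e^{-m_1k}.
\]
For large $k$ we have $u^{(k+1)}-u^{(k)}\in e^{k/4}\cS_{m_1}(k)$. This
difference is therefore within $2e^{-k/4}$ of a cocycle, for $\|\cdot\|_{m_0}$.
Subtracting these cocycles and summing, we solve $\delta u=\check f$ on the
interiors of the sets $B_s^{m_0}$ with vertices $\le m_0$.

We thus have a solution for each $m$. By Theorem \ref{runge} and polynomial
approximation, the difference of two solutions with indices $>m_1$ is a limit
of global cocycles for $\|\cdot\|_{m_0}$. The Mittag-Leffler procedure now
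gives a global solution.
\end{proof}

For the opposite direction we need a classical argument. A \emph{Runge pair}
consists of Stein open sets $V\subset U$ with $\cO(U)$ dense in $\cO(V)$.

\begin{lem}\label{serre}
Let $\pi:\Omega\to S$ be a local biholomorphism to a Stein manifold of
dimension $n$, and assume that $H^j(\Omega,\cO)=0$ for $j\ge q$. Let
$V\subset U$ be a Runge pair in a sufficiently small neighborhood of a point of
$S$. Then $H^j(\Omega_U,\cO)=0$ for $j\ge q$, and $H_j(\Omega_U,\Omega_V)=0$
for $j\ge n+q$.
\end{lem}

\begin{proof}
The completed tensor product with $\cO(U)$ is exact on Fr\'echet spaces. Hence
$H^j(\Omega\times U,\cO)=0$ for $j\ge q$. In degree $q-1$ every class comes
from $Z^{q-1}\hat\otimes\,\cO(U)$, where $Z^{q-1}$ is the space of closed
$(0,q-1)$-forms on $\Omega$.

Take $z:S\to\C^n$ holomorphic and giving coordinates near $\overline U$. The
equations $z_i(\pi(x))=z_i(y)$ define a chain of smooth hypersurfaces in
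$\Omega\times U$. By the long exact sequences, the vanishing for $j\ge q$
passes down the chain, and restriction is surjective in degree $q-1$. The last
member of the chain contains $\Omega_U$ as a union of components. This proves
the first assertion, for $U$ and for $V$. It also shows that every class in
$H^{q-1}(\Omega_V,\cO)$ contains a limit of closed forms on $\Omega_U$.

By the Fr\"olicher spectral sequence, $\Omega_U$ and $\Omega_V$ have no
homology in degrees $\ge n+q$, and every de Rham class of degree $n+q-1$ on
$\Omega_V$ contains a closed $(n,q-1)$-form. A cycle in $\Omega_V$ which bounds
in $\Omega_U$ is annihilated by all these forms, by the approximation just
obtained. So $H_{n+q-1}(\Omega_V)\to H_{n+q-1}(\Omega_U)$ is injective, and the
second assertion follows.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $S$ be a Stein manifold of dimension $n$, let $\pi:\Omega\to S$ be a local
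biholomorphism, for instance the inclusion of an open set, and let $q\ge1$. The
following are equivalent.
\begin{itemize}
\item[(a)] $H^j(\Omega,\cO)=0$ for all $j\ge q$.
\item[(b)] Every point of $S$ has an open neighborhood $U$ with
$H^j(\Omega_U,\cO)=0$ for all $j\ge q$.
\item[(c)] Every point of $S$ has a neighborhood in which all Runge pairs
$V\subset U$ satisfy $H_j(\Omega_U,\Omega_V)=0$ for all $j\ge n+q$.
\end{itemize}
When $S=\C^n$ they are also equivalent to
\begin{itemize}
\item[(d)] $H_j(\Omega,\Omega_{\{\re g>0\}})=0$ for all $j\ge n+q$ and all
polynomials $g$ of degree $\le2$.
\end{itemize}
\end{thm}

\begin{proof}
Clearly (a) implies (b), and (b) implies (c) by Lemma \ref{serre}.

Let $S=\C^n$. Then (d) implies (a) by Theorem \ref{single}. We deduce (d) from
(c) by the bumping method of \cite{AG}. Let $\rho$ be a smooth strictly
plurisubharmonic exhaustion function, and let $t_0>0$. Take finitely many
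functions $\chi_i\ge0$, supported in balls $B_i$ in which (c) holds, whose sum
is $\le1$ everywhere and equal to $1$ on $\{\rho\le t_0+1\}$. For small
$\epsilon$, the functions $\rho_i=\rho-\epsilon\sum_{l\le i}\chi_l$ are
plurisubharmonic.

For $0\le t\le t_0$, the sets $U_i=\{\rho_i<t\}$ increase from $\{\rho<t\}$ to
$\{\rho<t+\epsilon\}$. The sets $B_i\cap U_{i-1}\subset B_i\cap U_i$ form a
Runge pair. By excision, $H_j(\Omega_{U_i},\Omega_{U_{i-1}})=0$ for $j\ge n+q$.
Homology commutes with increasing unions, so the exact sequence of a triple
gives
\[
H_j(\Omega,\Omega_{\{\rho<0\}})=0,\qquad j\ge n+q .
\]
Taking $\rho=\eta(1+|z|^2)^2-\re g$ and letting $\eta$ decrease to $0$, we
obtain (d). The theorem is proved for $S=\C^n$.

Now let $S$ be arbitrary. If (c) holds and $B$ is a small coordinate ball, then
$\Omega_B$ satisfies (c) as a domain over $\C^n$, since a Runge pair remains
one after intersection with $B$. Thus (c) implies (b).

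Assume (b), and embed $S$ properly in some $\C^N$. By \cite{DG} there is a
neighborhood $T$ of $S$ with a holomorphic retraction $T\to S$ which is a
submersion, and there is a Stein neighborhood $T'$ with
$\overline{T'}\subset T$. The fiber product
$\widetilde\Omega=\Omega\times_ST'$ is a Riemann domain over $\C^N$. Near a
point of $\overline{T'}$, it is the part of a product $\Omega_U\times D$, with
$D$ a ball, which lies over a Stein open set. By Lemma \ref{serre} and its
proof, $\widetilde\Omega$ satisfies (b). Hence it satisfies (a), and so does
its holomorphic retract $\Omega$.
\end{proof}

\subsection{High powers of a line bundle}

Let $L$ be a holomorphic line bundle on a compact Hermitian manifold $X$ of
dimension $n$. Fix a finite cover by coordinate balls $B$ on which $L$ is
trivialized. A continuous metric is written $|u|e^{-\phi}$ in these
trivializations. The operator $\Delta_j=\db\db^*+\db^*\db$ on $(0,j)$-forms
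with values in $L^k$ is defined with the Hilbert space adjoint. It has discrete
spectrum.

\begin{thm}\label{weights}
Let ${\cal N}=\phi_0+{\cal N}_0$, where $\phi_0$ is a continuous weight and
${\cal N}_0$ is open in $C^\infty(X;\R)$. For $q\ge1$, the following are
equivalent.
\begin{itemize}
\item[(i)] For all $\phi\in{\cal N}$, $j\ge q$ and $\epsilon>0$, the spectrum
of $\Delta_j$ lies in $[e^{-\epsilon k},\infty[$ when $k$ is large.
\item[(ii)] If $\phi'\le\phi$ belong to $\cal N$ and agree outside a compact
subset of one of the balls $B$, then
\[
H_j(B\cap\{\phi'<\re g\},\,B\cap\{\phi<\re g\})=0
\]
for all $j\ge n+q$ and all polynomials $g$ of degree $\le2$.
\end{itemize}
In particular, if $\cal N$ is non-empty, (ii) implies that $H^j(X,L^k)=0$ for
$j\ge q$ and large $k$.
\end{thm}

\begin{proof}
Define $\cO^{-\phi}$ and $\cO^\infty$ on $X$ with sections of
$L^{-k}\otimes K_X$. By Serre duality, (i) concerns the Laplacians of this
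bundle in degrees $\le n-q$. It is equivalent to
\begin{equation}\label{g.2}
H^j(X,\cO^\infty/\cO^{-\phi})=0,\qquad j\le n-q,\ \phi\in{\cal N},
\end{equation}
at all saturated levels. Indeed, under (i) the Hodge decomposition gives
(\ref{rev.1}). If (i) fails, there are unit forms $\alpha$ of some degree
$\le n-q$, orthogonal to the exact forms, with $\ord\|\db\alpha\|<0$. They
violate (\ref{rev.1}).

Next, (\ref{g.2}) is equivalent to
\begin{equation}\label{g.3}
H^j_c(B,\cO^{-\phi'}/\cO^{-\phi})=0,\qquad j\le n-q,
\end{equation}
for all pairs as in (ii). One direction is the long exact sequence. For the
other, a partition of unity leads from $\phi$ to $\phi-\epsilon$ through such
pairs, if $\epsilon$ is small. Moreover $\cO^\infty/\cO^{-\phi}$ has an
exhaustive filtration whose quotients are all isomorphic to
$\cO^{\epsilon-\phi}/\cO^{-\phi}$.

By (\ref{rev.4}), (\ref{rev.5}) and Theorem \ref{vanish}, applied to
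$R_{-\phi'}/R_{-\phi}$, (ii) implies (\ref{g.3}).

Conversely, assume (\ref{g.3}) and put $\psi=\re g-\phi$, $\psi'=\re g-\phi'$.
Let ${\cal C}^\psi\subset\cO^\psi$ consist of the families of locally constant
functions. The holomorphic de Rham complex resolves
${\cal C}^{\psi'}/{\cal C}^\psi$ by sums of copies of
$\cO^{\psi'}/\cO^\psi\simeq\cO^{-\phi'}/\cO^{-\phi}$. So this sheaf has no
cohomology in degrees $\le n-q$. Choose a $\C$-linear form on families of
numbers which takes the value $1$ at $1$ and vanishes on families of negative
order. It exhibits $\C_{Z_0}$ as a direct summand of
${\cal C}^{\psi'}/{\cal C}^\psi$. Now (\ref{rev.5}) gives (ii).
\end{proof}

\section{Examples: complements of closed sets}\label{ex}

Let $Z\subset\C^n$ be closed and $\Omega=\C^n\setminus Z$. Condition (d) for
$\C^n$ itself says that $H^i_c(\{\re g\le0\})=0$ for $i<n$. By (\ref{rev.5})
and the long exact sequence, Theorem \ref{main} takes the following form:
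$H^j(\Omega,\cO)=0$ for all $j\ge q$ if and only if
\begin{equation}\label{e.1}
H^i_c(Z\cap\{\re g\le0\};\Q)=0\qquad\hbox{for }i<n-q,\ \deg g\le2 .
\end{equation}
These are the Lefschetz-type conditions satisfied by a complex submanifold of
codimension $q$. They pass to decreasing intersections of closed sets. So
(\ref{int.1}) passes to increasing unions, which extends the Behnke--Stein
theorem to every degree.

\begin{example}\rm
For $q=n-1\ge1$, (\ref{e.1}) says that no set $Z\cap\{\re g\le0\}$ has a
non-empty compact open subset. This is a form of the local maximum principle on
$Z$. For instance, $H^{n-1}(\C^n\setminus Z,\cO)=0$ whenever the closed set $Z$
is a union of any number of irreducible analytic sets of positive dimension.
\end{example}

\begin{example}\rm
Let $Z$ be the image of $\C^d/\Gamma$ under a closed embedding in $\C^n$, where
$\Gamma$ is a finite linear group. The groups in (\ref{e.1}) are the
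$\Gamma$-invariants of $H^i_c(\{\re h\le0\};\Q)$, with $h$ entire on $\C^d$.
They vanish for $i<d$, since $\{\re h>0\}$ is Runge. Hence
$H^j(\C^n\setminus Z,\cO)=0$ for $j\ge n-d$, however many equations $Z$
requires. Taking invariants uses rational coefficients. Torsion, which is the
obstruction to smooth metrics in \cite{Ot}, plays no part in the criterion.
\end{example}

\begin{thebibliography}{HSV}
\bibitem[AG]{AG} A.~Andreotti, H.~Grauert, {\it Th\'eor\`emes de finitude pour
la cohomologie des espaces complexes}, Bull. Soc. Math. France 90 (1962),
193--259.
\bibitem[Be1]{Be1} R.~Berman, {\it Bergman kernels and local holomorphic Morse
inequalities}, Math. Z. 248 (2004), 325--344.
\bibitem[Be2]{Be2} R.~Berman, {\it Tunneling, the Quillen metric and analytic
torsion for high powers of a holomorphic line bundle}, arXiv:1106.2965.
\bibitem[BS]{BS} R.~Berman, J.~Sj\"ostrand, {\it Asymptotics for Bergman-Hodge
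kernels for high powers of complex line bundles}, Ann. Fac. Sci. Toulouse Math.
16 (2007), 719--771.
\bibitem[CK]{CK} C.C.~Chang, H.J.~Keisler, {\it Model theory}, 3rd ed.,
North-Holland, 1990.
\bibitem[CS]{CS} S.-C.~Chen, M.-C.~Shaw, {\it Partial differential equations in
several complex variables}, AMS/International Press, 2001.
\bibitem[Co]{Co} S.C.~Coutinho, {\it A primer of algebraic $D$-modules},
Cambridge Univ. Press, 1995.
\bibitem[DK]{DK} A.~D'Agnolo, M.~Kashiwara, {\it Riemann-Hilbert correspondence
for holonomic D-modules}, arXiv:1311.2374.
\bibitem[DF]{DF} K.~Diederich, J.E.~Forn\ae ss, {\it Smoothing $q$-convex
functions and vanishing theorems}, Invent. Math. 82 (1985), 291--305.
\bibitem[DG]{DG} F.~Docquier, H.~Grauert, {\it Levisches Problem und Rungescher
Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. 140 (1960),
94--123.
\bibitem[ES]{ES} M.G.~Eastwood, G.~Vigna Suria, {\it Cohomologically complete
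and pseudoconvex domains}, Comment. Math. Helv. 55 (1980), 413--426.
\bibitem[HSV]{HSV} M.~Hitrik, J.~Sj\"ostrand, M.~Vogel, {\it Weyl laws for
exponentially small singular values of the $\db$ operator}, arXiv:2505.07292.
\bibitem[Ho]{Ho} L.~H\"ormander, {\it $L^2$ estimates and existence theorems
for the $\db$ operator}, Acta Math. 113 (1965), 89--152.
\bibitem[HM]{HM} C.-Y.~Hsiao, G.~Marinescu, {\it Asymptotics of spectral
function of lower energy forms and Bergman kernel of semi-positive and big line
bundles}, arXiv:1112.5464.
\bibitem[KS]{KS} M.~Kashiwara, P.~Schapira, {\it Sheaves on manifolds},
Springer, 1990.
\bibitem[Ku]{Ku} T.~Kuwagaki, {\it $\hbar$-Riemann-Hilbert correspondence},
arXiv:2202.04400.
\bibitem[LR]{LR} A.H.~Lightstone, A.~Robinson, {\it Nonarchimedean fields and
asymptotic expansions}, North-Holland, 1975.
\bibitem[Ma]{Ma} K.~Matsumoto, {\it On the cohomological completeness of
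$q$-complete domains with corners}, Nagoya Math. J. 168 (2002), 105--112.
\bibitem[Og]{Og} A.~Ogus, {\it Local cohomological dimension of algebraic
varieties}, Ann. of Math. 98 (1973), 327--365.
\bibitem[Ok]{Ok} K.~Oka, {\it Sur les fonctions analytiques de plusieurs
variables IX}, Japan. J. Math. 23 (1953), 97--155.
\bibitem[Ot]{Ot} J.C.~Ottem, {\it Ample subvarieties and $q$-ample divisors},
arXiv:1105.2500.
\bibitem[Sl]{Sl} Z.~S\l odkowski, {\it Local maximum property and
$q$-plurisubharmonic functions in uniform algebras}, J. Math. Anal. Appl. 115
(1986), 105--130.
\bibitem[So]{So} G.~Sorani, {\it Homologie des $q$-paires de Runge}, Ann.
Scuola Norm. Sup. Pisa 17 (1963), 319--332.
\bibitem[Va]{Va} V.~V\^aj\^aitu, {\it Cohomology groups of locally $q$-complete
morphisms with $p$-complete base}, Math. Scand. 79 (1996), 161--175.
\end{thebibliography}
\end{document}
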